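\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\heading}[1]{\vspace{1ex}\par\noindent{\bf\boldmath #1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\XX}{\mathcal{X}}
\DeclareMathOperator{\herdisc}{herdisc}
\DeclareMathOperator{\detlb}{detlb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\title{The Approximability of Hereditary Discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Matou\v{s}ek, Nikolov and Talwar showed that the $\gamma_2$ norm approximates the hereditary discrepancy of $N$ sets on $N$ points within a factor $O(\log^{3/2}N)$, and that their analysis is tight for this norm. We extend the tightness of the exponent to all efficient algorithms: a polynomial-time $O(\log^cN)$-approximation with $c<3/2$ would decide 3SAT on $n$ clauses in randomized time $2^{O(n^{1-\eps})}$ for some $\eps>0$. The best previous hardness factor was~$2$.

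Assuming only that NP has no randomized quasipolynomial-time algorithms, we rule out the factor $\log^{1/2-\eps}N$ for hereditary discrepancy and the factor $\log^{1-\eps}N$ for the determinant lower bound. The latter exponent is again the one achieved by $\gamma_2$.
\end{abstract}

\section{Introduction}

\heading{Hereditary discrepancy.}
Let $\FF$ be a system of subsets of a finite set $V$. A \emph{coloring} of $J\subseteq V$ is a vector $x\in\{-1,1\}^J$, and we write $x(F)=\sum_{v\in F\cap J}x_v$. The \emph{hereditary discrepancy} of $\FF$ is
\[
\herdisc\FF:=\max_{J\subseteq V}\ \min_{x\in\{-1,1\}^J}\ \max_{F\in\FF}|x(F)|.
\]
The \emph{determinant lower bound} $\detlb\FF$ of Lov\'asz, Spencer and Vesztergombi \cite{LSV86} is the maximum of $|\det B|^{1/j}$ over all $j$ and all $j\times j$ submatrices $B$ of the incidence matrix. We say that $\FF$ has \emph{size} $N$ if it has at most $N$ points and at most $N$ sets.

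\heading{Approximation by the $\gamma_2$ norm.}
Matou\v{s}ek, Nikolov and Talwar \cite{MNT20} proved that the factorization norm $\gamma_2$ of the incidence matrix satisfies
\begin{gather}
\frac{\gamma_2(\FF)}{O(\log N)}\le\herdisc\FF\le O(\sqrt{\log N}\,)\,\gamma_2(\FF),\label{e:mnt}\\
\detlb\FF\le\gamma_2(\FF)\le O(\log N)\detlb\FF.\label{e:mntdet}
\end{gather}
This norm can be computed efficiently, so $\herdisc$ can be approximated within $O(\log^{3/2}N)$ and $\detlb$ within $O(\log N)$. Their main application, a lower bound for Tusn\'ady's problem, has recently been improved to the exact order of magnitude \cite{Wei26,Wen26,Lei26}. The approximation factors have not been improved.

Examples in \cite{MNT20} show that each inequality in \eqref{e:mnt} is tight, but they leave open whether some other efficiently computable quantity does better. Jiang and Reis \cite{JR22} pointed out that a constant-factor approximation of $\detlb$ would give an $O(\log N)$-approximation of $\herdisc$. In the other direction, the strongest result we know of is that approximating $\herdisc$ within a factor below $2$ is NP-hard, due to Austrin, Guruswami and H{\aa}stad \cite{AGH17}.

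\heading{Results.}
We show that no efficiently computable quantity improves the exponent $3/2$, unless satisfiability is much easier than is currently known. Algorithms below may be randomized, with bounded error.

\begin{theorem}\label{t:main}
Let $1\le c<3/2$. Suppose that a polynomial-time algorithm approximates the hereditary discrepancy of set systems of size $N$ within a factor $O(\log^cN)$. Then 3SAT on $n$ clauses can be decided in time $2^{O(n^\alpha)}$ for every $\alpha>3/(6-2c)$.
\end{theorem}

We have $3/(6-2c)<1$; for instance, an $O(\log N)$-approximation would give the running time $2^{n^{3/4+o(1)}}$. So $3/2$ is the optimal exponent under the randomized form of the \emph{Satisfiability Hypothesis} of Stearns and Hunt \cite{SH90}, which says that 3SAT has no $2^{O(n^{1-\eps})}$-time algorithm for any $\eps>0$. We do not use the stronger Exponential Time Hypothesis, whose refutation was announced in \cite{Ope26}; see also \cite{MIT26}.

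A much weaker assumption suffices for a power of the logarithm, and for the optimal exponent in the case of $\detlb$.

\begin{theorem}\label{t:np}
Let $\eps>0$. Unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{\log^{O(1)}n})$, no polynomial-time algorithm approximates, for set systems of size $N$, either $\herdisc$ within $\log^{1/2-\eps}N$ or $\detlb$ within $\log^{1-\eps}N$.
\end{theorem}

In particular, under this assumption the route proposed in \cite{JR22} is closed. Two questions remain. Our bounds do not exclude a saving of $\log^{o(1)}N$ over \eqref{e:mnt}, and we could not obtain the exponent $3/2$ under the assumption of Theorem~\ref{t:np}.

\heading{The idea.}
Each set in our system is a union of \emph{pieces}, at most one from each of $L=\log^{1-\eps}N$ \emph{levels}. Level $\ell$ is obtained by hashing a fixed set system into $d_\ell$ cells, where $d_\ell$ grows geometrically.

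If the formula is satisfiable, a small dense subsystem survives all the hashings. Coloring it for all levels at once forces an imbalance $\sqrt L$ times larger than one level would require. These imbalances add up, to $L^{3/2}$ times that of one level.

If the formula is unsatisfiable, a set $J$ of points is difficult only at the level where $d_\ell$ is about $|J|$. The finer levels are sparse on $J$. Each coarser level has few constraints, but partial coloring still leaves an error there, and the sum of these errors limits us to the gap $\sqrt L$ of Theorem~\ref{t:np}. For Theorem~\ref{t:main} we cancel them with reserved sets of points, called \emph{absorbers}, whose flexibility comes from a little random noise in the construction.

\heading{Earlier ideas used.}
Lemma~\ref{l:product} adapts the proof of parallel repetition on expanders by Dinur and Steurer \cite{DS14}. Lemma~\ref{l:birthday} is a birthday repetition argument in the spirit of the work on densest subgraphs \cite{BKRW17,Man17}, with a conditioning step as in \cite{RT12}. Subsampling such instances appears in \cite{CCK20}. Random set systems with many more points than sets have very small discrepancy \cite{HR19,FS20}; Section~\ref{s:abs} proves a related statement for all restrictions of a system that is only partly random. The notion of an absorber is borrowed from \cite{RRS06}.

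\section{Tools}

Logarithms are binary, $c$ and $C$ denote positive constants, and $\dist$ is the Euclidean distance. Throughout, $N=2^\la$ with $\la$ a large even integer, and ``with high probability'' refers to $\la\to\infty$. We use the following known facts.

\begin{enumerate}
\item[(A)] (Chernoff) A sum $X$ of independent indicators with mean $\mu$ satisfies $\Pr[X\le\mu/2]\le e^{-\mu/8}$, $\Pr[X\ge2\mu]\le e^{-\mu/3}$, and $\Pr[X\ge a]\le2^{-a}$ for $a\ge6\mu$.
\item[(B)] (Talagrand; see \cite{Led01}) Let $x$ be uniform in $\{-1,1\}^n$. If $X\subseteq\{-1,1\}^n$ is nonempty, then $\E\exp(\dist(x,\conv X)^2/16)\le2^n/|X|$. If $f$ is convex and $1$-Lipschitz, then $\Pr[|f(x)-\E f|\ge u]\le Ce^{-cu^2}$.
\item[(C)] (Maurey; see \cite{Led01}) Let $\pi$ be a uniform permutation of $[n]$ and $S$ a set of permutations. Then $\Pr[\pi\in S]\cdot\Pr[d_H(\pi,S)\ge u]\le Ce^{-cu^2/n}$, where $d_H$ is the Hamming distance.
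\item[(D)] Let $\zeta$ be a centered Gaussian vector and $\KK$ a closed symmetric convex set. Then $\Pr[\zeta\in\KK+a]\le\Pr[\zeta\in\KK]$ for all $a$ \cite{And55}. For a symmetric slab $S$ we have $\Pr[\zeta\in\KK\cap S]\ge\Pr[\zeta\in\KK]\Pr[\zeta\in S]$ \cite{Kha67,Sid67}. For convex $\psi$, the value $\E\psi(\zeta)$ is monotone in the covariance matrix, by Jensen's inequality.
\end{enumerate}

The first lemma is the partial coloring lemma of Gluskin and Giannopoulos \cite{Gia97}. We recall the proof to fix the constants.

\begin{lemma}\label{l:partial}
If a closed symmetric convex set $\KK\subseteq\R^n$ has standard Gaussian measure at least $e^{-n/32}$, then $4\KK$ contains a vector in $\{-1,0,1\}^n$ with at least $n/4$ nonzero entries.
\end{lemma}

\begin{proof}
By the symmetry of $\KK$, each translate $\KK+x/4$ with $x\in\{-1,1\}^n$ has measure at least $e^{-n/16}$. So some point lies in more than $2^{0.9n}$ translates. A Hamming ball of radius $n/4$ is smaller than this, so two of the corresponding vectors $x,x'$ differ in at least $n/4$ places. Take $(x-x')/2$.
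\end{proof}

\begin{lemma}\label{l:balanced}
Let $Y$ be a matrix with at most $m$ rows, entries in $\{0,1,2\}$, and column set $A$, where $m\ge1$ and $|A|\le N$. There is $S\subseteq A$ with $|A\setminus S|\le\la^3m$ such that at least $2^{|S|-\la^3m}$ colorings $z$ of $S$ satisfy $Yz=0$.
\end{lemma}

\begin{proof}
Put $h=2\la m$ and suppose that $|A|\ge8h$. Let $x,x'$ be independent uniform colorings of $A$, and let $S_1$ be the set where they differ. Since $Yx$ takes at most $2^{h-1}$ values, $\Pr[Yx=Yx']\ge2^{1-h}$. By (A), $\Pr[|S_1|<|A|/4]\le2^{-h}$. Given $S_1$, the vector $(x-x')/2$ is a uniform coloring of $S_1$. So for some $S_1$ with $|S_1|\ge|A|/4$, at least a $2^{-h}$ fraction of its colorings lie in the kernel of $Y$. We repeat this on $A\setminus S_1$, and so on. After at most $3\la$ rounds fewer than $8h$ columns remain, and we let $S$ be the union of the sets found.
\end{proof}

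Let $\|G\|_*$ be the sum of the singular values $\sigma_i$ of $G$. It is convex, and on matrices with at most $n$ rows or at most $n$ columns it is $\sqrt n$-Lipschitz in the Frobenius norm $\|\cdot\|_F$.

\begin{lemma}\label{l:nuclear}
Let $G$ have independent uniform signs in $m$ prescribed positions, at most $a$ per row and at most $b$ per column, and zeros elsewhere. Then $\E\|G\|_*\ge m/\sqrt{a+b}$.
\end{lemma}

\begin{proof}
We have $\sum\sigma_i^2=m$ and $\E\sum\sigma_i^4=\E\|GG^T\|_F^2\le m(a+b)$. H\"older's inequality gives $m\le(\E\sum\sigma_i)^{2/3}(\E\sum\sigma_i^4)^{1/3}$.
\end{proof}

\section{From satisfiability to schemes}

Both reductions pass through the same intermediate problem. A \emph{scheme} consists of a set $U$ of \emph{atoms}, partitioned into \emph{stations}, a set $\Omega$ of \emph{candidates}, and a rational probability distribution $\mu_v$ on $U$ for each $v\in\Omega$. It comes with positive integers $M,t_0$ and a number $\theta\ge\sqrt\la$ such that $M\ge2^\theta$ and $|U|,|\Omega|,M,t_0\le N^{1/4}$.

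\begin{itemize}
\item The scheme is \emph{planted} if there are nonempty $U^*\subseteq U$ and $\Omega^*\subseteq\Omega$ such that $U^*$ has at most $t_0$ atoms in each station, $\mu_v(U^*)=1$ for all $v\in\Omega^*$, and $\sum_{v\in\Omega^*}\mu_v(u)=M$ for all $u\in U^*$.
\item The scheme is \emph{sparse} if for every $R\subseteq U$ with at most $2^\theta t_0$ atoms in each station, at most $2^{-\theta}M|R|$ candidates have $\mu_v(R)\ge\la^{-600}$.
\end{itemize}

The next theorem is proved in Sections \ref{s:system}--\ref{s:abs}.

\begin{theorem}\label{t:gap}
A randomized polynomial-time (in $N$) algorithm turns a scheme into a set system $\FF$ of size $N$ for which the following holds with high probability, where $w=\la^{500}$ and $L=\Theta(\theta/\log\la)$.
\begin{enumerate}
\item[\rm(a)] If the scheme is planted, then $\herdisc\FF=\Omega(L^{3/2}\sqrt w)$ and $\detlb\FF=\Omega(L\sqrt w)$.
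\item[\rm(b)] If it is sparse, then $\herdisc\FF=O(\la\sqrt w)$ and $\detlb\FF=O(\sqrt w)$.
\item[\rm(c)] If it is sparse and has only one station, then $\herdisc\FF=O(\sqrt w\log\la)$.
\end{enumerate}
\end{theorem}

We build schemes from the nearly linear PCP theorem, combined with the preprocessing lemma of the same paper.

\begin{theorem}[Dinur \cite{Din07}]\label{t:pcp}
There are constants $\eps_0,\kappa>0$ and $d_0\ge2$, a finite alphabet $\Sigma$, and a polynomial-time reduction with the following properties. It maps a 3CNF formula with $n$ clauses to a $d_0$-regular multigraph on $k\le n\log^{O(1)}n$ vertices, with a set of admissible label pairs for each edge (all pairs for loops). The random walk on the graph has second eigenvalue at most $1-\kappa$. If the formula is satisfiable, some labeling by $\Sigma$ satisfies all edges. Otherwise every labeling violates at least an $\eps_0$ fraction of them.
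\end{theorem}

We may assume that $k$ is large, and we view the graph as having $d_0k$ arcs. A \emph{literal} is a pair consisting of a vertex and a label. In both schemes the atoms are all $r$-tuples of literals, for a suitable $r$, and $\la:=8r\lceil\log(d_0|\Sigma|^2k)\rceil$.

\subsection{The product scheme}

Let $r=\lceil\log^ak\rceil$ for a constant $a\ge2$. Two atoms are in the same station if they have the same tuple of vertices. A candidate is an $r$-tuple of arcs, each with an admissible pair of labels. The distribution $\mu_v$ picks one of the two literals in each coordinate, uniformly and independently. We set $M=d_0^r$ and $t_0=1$. If the formula is satisfiable, the atoms and candidates that agree with a satisfying labeling show that the scheme is planted.

\begin{lemma}\label{l:product}
If the formula is unsatisfiable, the product scheme is sparse with $\theta=c_1r$, for a constant $c_1\in(0,1)$.
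\end{lemma}

\begin{proof}
We first find constants $p\ge2$ and $\eta>0$ such that every nonnegative function $f$ on literals satisfies
\begin{equation}\label{e:one}
\sum_{ij}\ \sum_{(\sigma,\sigma')\text{ adm.}}\Bigl(\frac{f(i,\sigma)+f(j,\sigma')}2\Bigr)^p\le(1-\eta)\,d_0\sum_iF(i)^p,
\end{equation}
where $ij$ runs over the arcs and $F(i)=\sum_\sigma f(i,\sigma)$.

Normalize so that $g:=F^{p/2}$ has $\E g^2=1$ for a uniform vertex, and divide \eqref{e:one} by $d_0k$. Give each vertex $i$ a label maximizing $f(i,\cdot)$. Every other label has $f(i,\sigma)\le F(i)/2$. Hence the terms involving such a label contribute at most $2|\Sigma|^2(3/4)^p$. By convexity, the remaining terms contribute at most
\[
S:=\E_{ij}\Bigl[\mathbf 1_{ij\text{ is satisfied}}\Bigl(\frac{g(i)+g(j)}2\Bigr)^2\Bigr].
\]
Let $\delta^2$ be the variance of $g$. The spectral gap gives $S\le1-\kappa\delta^2/2$. Writing $g=\E g+(g-\E g)$ gives $\sqrt S\le\sqrt{1-\eps_0}+\delta$. Using the first bound for $\delta\ge\eps_0/4$ and the second otherwise, we get $S\le1-2\eta$ with $\eta>0$ independent of $p$. So \eqref{e:one} holds for large $p$.

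Now let $f$ be a nonnegative function on atoms. We apply \eqref{e:one} in the first coordinate, with the other coordinates of the candidate fixed. Then, for each vertex $i$, we apply induction on $r$ to $\sum_\sigma f((i,\sigma),\cdot)$. This yields
\[
\sum_{v\in\Omega}(\E_{\mu_v}f)^p\le(1-\eta)^rM\sum_{\text{stations }A}\Bigl(\sum_{u\in A}f(u)\Bigr)^p.
\]
Take for $f$ the indicator of $R$. The number of candidates with $\mu_v(R)\ge\la^{-600}$ is then at most $\la^{600p}(1-\eta)^r2^{\theta(p-1)}M|R|$. For $\theta=\eta r/p$ this is at most $2^{-\theta}M|R|$.
\end{proof}

\subsection{The birthday scheme}

Let $r=\lceil k^\alpha\rceil$ for a constant $\alpha\in(3/4,1)$. Two literals \emph{conflict} if they give different labels to one vertex or violate an edge. A candidate is a $2r$-tuple of literals with no conflict; repetitions are allowed. The distribution $\mu_v$ is that of the first $r$ entries of a uniformly permuted copy of $v$. There is a single station, and $M=t_0=k^r$. Again a satisfying labeling shows that the scheme is planted.

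\begin{lemma}\label{l:birthday}
If the formula is unsatisfiable, the birthday scheme is sparse with $\theta=c_2r^2/k$, for a constant $c_2>0$.
\end{lemma}

\begin{proof}
Let $|R|\le2^\theta k^r$, and suppose that more than $2^{-\theta}k^r|R|$ candidates have $\mu_v(R)\ge\la^{-600}$. Let $(v_1,\ldots,v_{2r})$ be uniform among them. This sequence is exchangeable.

By (C), with probability at least $1-r^{-2}$ the tuple $(v_1,\ldots,v_r)$ is within Hamming distance $r^{2/3}$ of $R$. So its entropy is at most $\log|R|+O(r^{2/3}\log k)\le\log|R|+\theta$; here we use $\alpha>3/4$. The numbers $h_j:=H(v_{j+1}\mid v_1,\ldots,v_j)$ are nonincreasing, and we obtain
\[
\sum_{j<r}h_j\le r\log k+2\theta,\qquad\sum_{r\le j<2r}h_j>r\log k-2\theta.
\]
Hence there is $j<r$ with
\begin{equation}\label{e:flat}
h_j-h_{j+r}\le4\theta/r,\qquad h_j\ge h_{j+r}\ge\log k-6\theta/r=\log k-o(1).
\end{equation}
Put $Z=(v_1,\ldots,v_j)$, $W=(v_{j+1},\ldots,v_{j+r})$ and $u=v_{j+r+1}$. Let $\nu$ be the law of $u$ given $Z$, and let $\Gamma(W)$ be the set of literals that conflict with an entry of $W$. Since $u\notin\Gamma(W)$, the law of $u$ given $Z,W$ has relative entropy at least $\nu(\Gamma(W))$ with respect to $\nu$. Therefore
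\begin{equation}\label{e:info}
\E\,\nu(\Gamma(W))\le h_j-h_{j+r}\le4c_2r/k.
\end{equation}
We show that the left-hand side is $\Omega(r/k)$ with a constant independent of $c_2$, which is a contradiction for small $c_2$.

Call a literal \emph{heavy} if its $\nu$-mass is at least $\eta/k$. The other literals have total mass at most $|\Sigma|\eta$. So, for a small constant $\eta$, if there are at most $(1-\eps_0/4)k$ heavy literals, then $H(\nu)\le\log k-\eps_0/4$. We always have $H(\nu)\le\log(|\Sigma|k)$, and $\E H(\nu)=h_j$. By \eqref{e:flat}, with probability $\Omega(1)$ there are more than $(1-\eps_0/4)k$ heavy literals.

By Theorem~\ref{t:pcp}, a conflict-free set has at most $(1-\eps_0/2)k$ literals. So in the event just described, a maximal matching of conflicting heavy literals covers at least $\eps_0k/4$ of them. Fix such a matching for each $Z$. Then $u$ is a matched literal with probability $\Omega(1)$.

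Let $q$ be the probability that $u$ occurs in $W$. Then $h_{j+r}\le1+q\log r+(1-q)\log(|\Sigma|k)$, and \eqref{e:flat} gives $q=o(1)$. By exchangeability, each entry of $W$ is matched and differs from all other entries with probability $\Omega(1)$. The partners of these entries are distinct heavy literals in $\Gamma(W)$. Thus $\E\,\nu(\Gamma(W))=\Omega(r/k)$, contradicting \eqref{e:info}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $3/(6-2c)<\alpha<1$ and use the birthday scheme. Then $\la=\Theta(k^\alpha\log k)$ and $L=\la^{2-1/\alpha-o(1)}$. The ratio of the bounds in (a) and (c) of Theorem~\ref{t:gap} is $\la^{3-3/(2\alpha)-o(1)}$, which grows faster than $\la^c$. So the approximation algorithm decides satisfiability, in time $N^{O(1)}\le2^{n^{\alpha+o(1)}}$. As $\alpha$ was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:np}]
Use the product scheme with large $a$. Then $N$ is quasipolynomial in $n$ and $L=\la^{a/(a+1)-o(1)}$. Parts (a) and (b) of Theorem~\ref{t:gap} give the gap $\Omega(L^{3/2}/\la)$ for $\herdisc$ and the gap $\Omega(L)$ for $\detlb$.
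\end{proof}

\section{The set system}\label{s:system}

We make no attempt to optimize the following parameters:
\begin{gather*}
w=\la^{500},\quad s=\la^{42},\quad\tau=\la^{248},\quad K=\la^{800},\quad L=\lfloor\theta/\log K\rfloor-2,\\
q_\ell=t_0K^\ell,\quad d_\ell=wLq_\ell\quad(\ell\in[L]),\qquad D=t_0K^{L+1},\qquad\Delta=wL^2/100.
\end{gather*}
Note that $L\le\la$, $\la^2\tau=\sqrt w$, and $d_L\le D\le2^\theta t_0/w$.

A \emph{fiber} is a triple $(y,i,u)\in[w]\times\mathbb Z_L\times U$. A \emph{cell} of level $\ell$ is a tuple $(y,i,A,b)$, where $y\in[w]$, $i\in\mathbb Z_L$, $A$ is a station, and $b\in[q_\ell]$. The \emph{site} of this cell is $(y,A)$. All random choices below are independent.

\begin{enumerate}
\item Each candidate is put into the ground set $V$ with probability $\Delta/M$.
\item For each \emph{pair} $(v,y)\in\Omega\times[w]$ we draw an atom $\phi(v,y)$ from $\mu_v$ and a uniform class $\chi(v,y)\in\mathbb Z_L$. The pair \emph{lies in} the fiber $(y,\chi(v,y),\phi(v,y))$.
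\item At each level $\ell$, each fiber $f=(y,i,u)$ is hashed to a cell $\pi_\ell(f)=(y,i,A,b)$, where $A$ is the station of $u$ and $b$ is uniform.
\item For each pair $(v,y)$ and level $\ell$ we \emph{place} $v$ in one cell. With probability $1-s/w$ this is $\pi_\ell(f)$, where $f$ is the fiber of the pair. Otherwise the placement is \emph{noisy}, and the last coordinate of $\pi_\ell(f)$ is replaced by a fresh uniform one.
\item Each placement is \emph{retained} with probability $1/2$.
\end{enumerate}

We call the outcome of steps 1--4 the \emph{pattern}. The \emph{piece} of a cell is the set of points of $V$ retained in it, and $B_\ell$ is the incidence matrix of the pieces of level $\ell$. Each column of $B_\ell$ has at most $w$ ones.

For every fiber $(y,i,u)$ and every $I\subseteq[L]$, the system $\FF$ contains the union of the pieces of the cells
\[
\pi_\ell(y,i+\ell,u),\qquad\ell\in I.
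\]
These cells have a common site. Their pieces are disjoint, because the classes $i+\ell$ are distinct. There are at most $N$ sets and at most $N$ cells in total.

\subsection*{The planted case}

\begin{proof}[Proof of Theorem~\ref{t:gap}(a)]
Let $t=|U^*|$, $V^*=V\cap\Omega^*$ and $n=|V^*|$. Since $|\Omega^*|=Mt$, with high probability $t\Delta/2\le n\le2t\Delta$.

Consider the $twL^2=100t\Delta$ combinations $(f,\ell)$ of a level and a fiber whose atom is in $U^*$. For each of them, the expected number of points of $V^*$ placed in $\pi_\ell(f)$ through $f$ without noise is $(1-s/w)\Delta/L$. By (A), with high probability all these numbers are at least $m:=\lfloor wL/300\rfloor$.

Call $(f,\ell)$ \emph{good} if no other fiber with atom in $U^*$ is hashed to $\pi_\ell(f)$. This fails with probability at most $t_0/q_\ell\le1/K$. So with high probability at least $50t\Delta$ combinations are good, and their cells are distinct. We fix such a pattern, mark $m$ placements of points of $V^*$ in each good cell, and condition on the retention of all unmarked placements.

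Let $x$ be a coloring of $V^*$. For the piece $P$ of a good cell, $x(P)$ takes each integer value with probability at most $m^{-1/2}$. So $|x(P)|\ge\sqrt m/8$ with probability at least $1/2$, independently for different cells. By (A), fewer than $100t\Delta/8$ good cells have this property with probability at most $e^{-3t\Delta}$. This allows a union bound over the at most $2^{2t\Delta}$ colorings.

The combinations split into diagonals $\{((y,i+\ell,u),\ell):\ell\in[L]\}$. So for every $x$, some diagonal has $L/8$ pieces with $|x(P)|\ge\sqrt m/8$, and for half of them $x(P)$ has the same sign. The union of the latter is in $\FF$. Hence $\herdisc\FF\ge L\sqrt m/128=\Omega(L^{3/2}\sqrt w)$.

For the determinant, let $B$ be the incidence matrix of the good pieces on $V^*$. We have $B=\bar B+G/2$, where $\bar B$ is fixed and $G$ has random signs in the marked positions. By symmetry $\E\|B\|_*\ge\frac12\E\|G\|_*$, which is $\Omega(n\sqrt{wL})$ by Lemma~\ref{l:nuclear}. By (B), $\|B\|_*=\Omega(n\sqrt{wL})$ with high probability. Since $\|B\|_F^2\le nwL$, there is $j=\Omega(n)$ with $\sigma_j(B)=\Omega(\sqrt{wL})$.

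Let $A$ be the incidence matrix on $V^*$ of the $n':=twL2^L$ sets given by $(y,i,u)$ and $I$ with $u\in U^*$, listed with multiplicity. Averaging over $I$ shows that $\|Ax\|_2^2\ge2^{L-2}\|Bx\|_2^2$ for all real $x$. So $\sigma_j(A)=\Omega(\sqrt{n'/t})$. As in \cite{MNT20}, the Binet--Cauchy formula gives
\[
\sigma_j(A)^{2j}\le\binom{n'}j\binom nj(\detlb\FF)^{2j}.
\]
Therefore $\detlb\FF\ge j\sigma_j(A)/(e\sqrt{nn'})=\Omega(\sqrt{n/t})=\Omega(L\sqrt w)$.
\end{proof}

\section{The sparse case}

From now on the scheme is sparse. The \emph{load} of a site $(y,A)$ for a set $J$ of candidates is the number of $v\in J$ with $\phi(v,y)\in A$. The loads sum to $w|J|$. A site is \emph{light} for $J$ if its load is at most $D$.

\begin{lemma}\label{l:fibers}
With high probability, for every $J\subseteq V$ the pairs in $J\times[w]$ at light sites can be divided into \emph{regular} and \emph{exceptional} ones, with at most $\la^2$ regular pairs in each fiber and at most $\la$ exceptional pairs for each point.
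\end{lemma}

\begin{proof}
For $J_1\subseteq\Omega$, let $R(J_1)$ be the set of atoms $\phi(v,y)$ with $v\in J_1$ whose pair is at a site light for $J_1$. It has at most $w|J_1|$ atoms, and at most $wD\le2^\theta t_0$ in each station. Say that $J_1$ \emph{catches} $v$ if $\phi(v,y)\in R(J_1)$ for at least $\la$ indices $y$.

Fix a nonempty $J_1$ and its atoms. The other candidates are selected and caught independently. By sparsity, the expected number of caught points in $V\setminus J_1$ is at most
\[
\frac\Delta M\cdot2^{-\theta}Mw|J_1|+|\Omega|(w\la^{-600})^\la\le2|J_1|.
\]
By (A) and a union bound, with high probability every $J_1$ catches at most $3\la|J_1|$ points of $V$.

Let $\emptyset\ne J'\subseteq J$. Call a pair at a site light for $J$ \emph{crowded} if its fiber contains at least $\la^2$ pairs of $J'\times[w]$. We claim that some point of $J'$ has fewer than $\la$ crowded pairs. Otherwise, sample $J_1\subseteq J'$ with density $1/(4\la)$. Sites light for $J$ are light for $J_1$, so each point of $J'$ is caught with probability at least $1-\la e^{-\la/4}>3/4$. This contradicts $3\la\,\E|J_1|=\frac34|J'|$.

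Starting from $J'=J$, we remove such a point, declare its crowded pairs exceptional and its other pairs at light sites regular, and repeat. When a fiber receives its first regular pair, fewer than $\la^2$ of its pairs are left.
\end{proof}

\begin{lemma}\label{l:split}
With high probability, each point has at most $2s$ noisy placements at each level, and the following holds for all $J\subseteq V$ and all $\ell$. The submatrix of $B_\ell$ with columns in $J$ and rows at light sites is a sum $B'+B''$ of $0/1$ matrices such that
\begin{itemize}
\item a row of $B'$ at a site of load $n$ has at most $\la^4(1+n/q_\ell)$ ones;
\item a column of $B''$ has at most $3s$ ones.
\end{itemize}
The pattern alone determines which placements go to $B'$ and which to $B''$.
\end{lemma}

\begin{proof}
The first claim follows from (A). For a cell $e$, let $n_e(J)$ be the load of its site. Given $J'$ and a set $Q$ of cells of level $\ell$, count the fibers that contain a pair of $J'\times[w]$ and are hashed into $Q$. This is a sum of independent indicators with mean at most $\sum_{e\in Q}n_e(J')/q_\ell$. By (A) and a union bound, with high probability it is at most
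\[
\sum_{e\in Q}\bigl(6n_e(J')/q_\ell+2\la\bigr)+2\la|J'|
\]
for all $\ell$, $J'$ and $Q$.

Fix $J$, and view the non-noisy placements of regular pairs as edges between points and cells. Give a point the capacity $2\la^3$ and a cell $e$ the capacity $\lceil\la^2(6n_e(J)/q_\ell+2\la)\rceil$. By the above, every vertex set spans at most as many edges as its total capacity. By Hall's theorem, the edges can be assigned to their endpoints within the capacities. The edges assigned to cells go to $B'$. All other placements go to $B''$, and a point has at most $2\la^3+\la+2s\le3s$ of them.
\end{proof}

Given $J$, we call a cell of level $\ell$ at a site of load $n$
\[
\emph{overfull}\text{ if }n>\la^3d_\ell,\qquad\emph{underfull}\text{ if }n\le\la^{-12}d_\ell,
\]
and \emph{critical} otherwise. Underfull cells are at light sites. Since $K>\la^{15}$, each site has at most one critical level. Let $\KK_J\subseteq\R^J$ be the intersection of the following slabs, where $b,b',b''$ are the rows of a cell in $B_\ell,B',B''$, and $C_1$ is a large constant:
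\[
\begin{array}{ll}
|\langle b,x\rangle|\le1/5&\text{for overfull cells},\\
|\langle b,x\rangle|\le C_1\sqrt w&\text{for critical cells},\\
|\langle b',x\rangle|\le\tau\ \text{ and }\ |\langle b'',x\rangle|\le\tau&\text{for underfull cells}.
\end{array}
\]

\begin{lemma}\label{l:slabs}
If $|J|\ge\la$, the product of the standard Gaussian measures of these slabs is at least $e^{-|J|/64}$.
\end{lemma}

\begin{proof}
A site of load $n$ has at most $2n/(\la^3w)$ overfull cells. So there are at most $2|J|/\la^3$ of them in total, and each of their slabs has measure at least $1/N$.

A slab $|\langle b,x\rangle|\le h$ has measure at least $\exp(-C\|b\|_2^2/h^2)$. Each pair is placed in at most one critical cell, so the critical rows have $\sum\|b\|_2^2\le w|J|$. Their slabs contribute at least $\exp(-C|J|/C_1^2)$. Similarly, the rows $b''$ contribute at least $\exp(-3CsL|J|/\tau^2)$.

Finally, $\|b'\|_2^2\le\la^4(1+\la^{-12}wL)\le2\tau^2/\la^3$. So each of these at most $N$ slabs has measure at least $1-2e^{-\la^3/4}$, and their product is at least $1/2$.
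\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gap}(b)]
A set $F\in\FF$ is a disjoint union of pieces from one site, at most one of them critical. So $|x(F)|\le C_1\sqrt w+2L\tau\le C\sqrt w$ for all $x\in\KK_J$. For $|J|\ge\la$, by (D) and Lemmas \ref{l:slabs} and \ref{l:partial} we can color a quarter of $J$ with error $O(\sqrt w)$. After at most $3\la$ such steps fewer than $\la$ points remain, and we color them arbitrarily. Hence $\herdisc\FF=O(\la\sqrt w)$.

Let $B$ be a nonsingular $j\times j$ submatrix of the incidence matrix, with column set $J$. If $j<\la$, then $|\det B|^{1/j}\le\sqrt j\le\sqrt w$. Otherwise the set $\{x:\|Bx\|_\infty\le C\sqrt w\}$ contains $\KK_J$. Its volume $(2C\sqrt w)^j/|\det B|$ is at least its Gaussian measure, and hence at least $e^{-j/64}$. So $|\det B|^{1/j}=O(\sqrt w)$.
\end{proof}

\section{Absorbers}\label{s:abs}

We now assume that there is one station. Then level $\ell$ has exactly $d_\ell$ cells, and all loads for $J$ equal $|J|$. So whole levels are overfull, critical or underfull. Set
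\[
\beta=\la^{-14},\qquad\rho=\la^{262},\qquad T_\ell=8\rho d_\ell.
\]
The next proposition says that any $T_\ell$ points can cancel a large range of errors at level $\ell$, while hardly affecting the other levels.

\begin{prop}\label{p:abs}
With high probability, for every $\ell$ and every $A\subseteq V$ with $|A|=T_\ell$, there are $A'\subseteq A$ and a compact symmetric convex set $\CC\subseteq\R^{d_\ell}$ with the following properties.
\begin{enumerate}
\item[\rm(i)] For every $\xi\in\CC$ there is a coloring $z$ of $A'$ with $\|B_\ell z-\xi\|_\infty\le\tau$ and $\|B_{\ell'}z\|_\infty\le2\tau$ for all $\ell'\ne\ell$.
\item[\rm(ii)] If level $\ell$ is critical for $J\subseteq V$, then the set of $x\in\R^J$ with $B_\ell x\in\la^{-2}\CC+[-\tau,\tau]^{d_\ell}$ has standard Gaussian measure at least $e^{-|J|/64}$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $d=d_\ell$ and $T=T_\ell$. Split $A$, in a fixed way, into $p=8\la^{117}$ blocks of size $\la^{145}d$. Put $m_1=\la^{187}/2$ and $m_2=pm_1=4\rho s$.

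\heading{The noise matrix.}
For a fixed set of $\la^{145}d$ candidates and a fixed set $Q$ of cells of level $\ell$, the number of noisy placements of these candidates in $Q$ is a sum of independent indicators with mean $2m_1|Q|$. If $|Q|\ge\beta d$, it is below $m_1|Q|$ with probability at most $\exp(-\la^{173}d/8)$. There are at most $2^dN^{\la^{145}d}$ choices of the two sets. So with high probability every possible block, at every level, has at least $m_1$ noisy placements in all but $\beta d$ cells. We fix a pattern with this property and those of Lemma~\ref{l:split}.

For each block, mark $m_1$ noisy placements in every cell that has this many. On the columns $A$ write
\[
B_\ell=\bar B+G/2,
\]
where $G$ is $+1$ or $-1$ at a marked placement according to whether it is retained, and $0$ elsewhere. The matrix $\bar B$ does not depend on the marked retention bits. The matrix $G$ has at least $(1-\beta)dm_2$ nonzero entries, at most $m_2$ per row and at most $2s$ per column.

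\heading{Balanced colorings.}
For $\ell'>\ell$ we have $|A|\le q_{\ell'}\le D$. So Lemma~\ref{l:split} splits $B_{\ell'}$ on $A$ as $B'+B''$, with row sums of $B'$ at most $2\la^4$. Let $Y$ consist of the rows of $2\bar B$, the rows of all levels below $\ell$, and those rows of the matrices $B''$ for $\ell'>\ell$ that have more than $\tau$ ones. It has at most $2d+3sLT/\tau\le\la^{58}d$ rows.

We apply Lemma~\ref{l:balanced} to $Y$ on each block $a$, with $m=\la^{58}d$. It gives a subset $S_a$ of the block and the symmetric set $X_a$ of its colorings in the kernel of $Y$, which we extend by zeros to the block. Define
\[
A'=\bigcup_aS_a,\qquad\XX=\prod_a\conv X_a\subseteq\R^A,\qquad\CC=\tfrac12G\XX.
\]
The set $\XX$ does not depend on the marked bits. For a uniform coloring $x$ of $A$, fact (B) gives
\begin{equation}\label{e:near}
\E\dist(x,\XX)^2\le13p\la^{61}d=13T/s^2.
\end{equation}

\heading{Property (i).}
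Every $z\in\prod_aX_a$ satisfies $B_\ell z=Gz/2$. It has zero error at the lower levels, and error at most $2\la^4+\tau$ at the higher ones. Given $\xi=G\bar z/2$ with $\bar z\in\XX$, choose the blocks $z_a\in X_a$ independently so that $\E z=\bar z$. Each coordinate of $Gz/2$ is a sum of $p$ independent terms in $[-m_1/2,m_1/2]$. By Hoeffding's inequality it deviates from its mean by more than $\tau$ with probability at most $2\exp(-2\tau^2/(pm_1^2))=2e^{-\la^5}$. This proves (i).

\heading{Two estimates valid for all $A$.}
Condition on all retention bits except the marked ones. Let $g$ be standard Gaussian in $\R^d$, and define
\[
f(G):=\E_g\dist(G^Tg/s,\XX).
\]
This function is convex and $(1/s)$-Lipschitz in the Frobenius norm.

To bound its mean over $G$, replace by zero those coordinates of $G^Tg/s$ that are outside $[-1,1]$. Given $G$, each coordinate is Gaussian with variance at most $2/s$, so the vector moves by at most $1$ in expectation. Given $g$, the truncated coordinates are independent and symmetric. Unbiased rounding to $\pm1$ therefore turns them into a uniform coloring. By Jensen's inequality and \eqref{e:near}, $\E f\le4\sqrt T/s$.

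Next, Lemma~\ref{l:nuclear} gives $\E\|G\|_*\ge(1-2\beta)d\sqrt{m_2}$, and we have $\la\sqrt{Td}\le\beta d\sqrt{m_2}$. So by (B), except with probability $Ce^{-c\la^2T}$,
\begin{equation}\label{e:two}
f(G)\le2\la\sqrt T/s,\qquad\|G\|_*\ge(1-3\beta)d\sqrt{m_2}.
\end{equation}
There are at most $N^T$ sets $A$. Hence with high probability \eqref{e:two} holds for all $\ell$ and $A$.

\heading{Property (ii).}
Since $\|G\|_F^2\le dm_2$, the $d$ singular values of $G$ satisfy $\sum_i(\sigma_i-\sqrt{m_2})^2\le6\beta dm_2$. So all but $24\beta d$ of them lie in $[\frac12\sqrt{m_2},\frac32\sqrt{m_2}]$. Let $P$ be the orthogonal projection onto the span of the corresponding left singular vectors, and let $E_0=\ker P$.

The Gaussian vector $PGG^Tg/s$ has covariance at least $(m_2/4s)^2P=\rho^2P$. Its expected distance from $PG\XX$ is at most $\frac32\sqrt{m_2}f(G)\le17\la^{242}\sqrt d$. We rescale by $1/(2\la^2)$ and use (D). It follows that every centered Gaussian vector $\zeta$ with covariance at most $\frac14\la^{520}I$ satisfies
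\begin{equation}\label{e:gauss}
\E\dist(\zeta,\la^{-2}\CC+E_0)\le9\la^{240}\sqrt d.
\end{equation}

Let level $\ell$ be critical for $J$, and let $x$ be standard Gaussian in $\R^J$. The covariance of $B_\ell x$ has trace at most $w|J|\le\la^{503}d$. So its eigenvectors with eigenvalue above $\la^{517}$ span a subspace $E_1$ of dimension at most $\beta d$. We apply \eqref{e:gauss} to the component of $B_\ell x$ orthogonal to $E_1$. By Markov's inequality, with probability at least $1/2$ we have $\|B_\ell x\|_2\le N$ and
\[
B_\ell x\in\la^{-2}\CC+E_0+E_1+u\quad\text{for some $u$ with }\|u\|_2\le36\la^{240}\sqrt d.
\]
At most $72^2\la^{-16}d\le\beta d$ coordinates of $u$ exceed $\tau/2$ in absolute value. Thus in this event
\[
B_\ell x\in\la^{-2}\CC+[-\tau/2,\tau/2]^d+u',
\]
where $\|u'\|_2\le3N$ and $u'$ lies in the span of $E_0$, $E_1$ and $\lfloor\beta d\rfloor$ coordinate vectors. There are at most $N^{\beta d}$ such spans, each of dimension at most $26\beta d$. So all possible $u'$ can be covered by $N^{28\beta d}$ unit balls.

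Consequently, $N^{28\beta d}$ translates of $\la^{-2}\CC+[-\tau,\tau]^d$ together contain $B_\ell x$ with probability at least $1/2$. By (D), the untranslated set contains it with probability at least $\frac12N^{-28\beta d}$. Since $|J|>\la^{-12}d=\la^2\beta d$, this is at least $e^{-|J|/64}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gap}(c)]
Let $J\subseteq V$. Let $\ell^*$ be the largest level with $2T_{\ell^*}\le|J|$, or $0$ if there is none. For $\ell\le\ell^*$ choose disjoint sets $A_\ell\subseteq J$ of size $T_\ell$, and let $A'_\ell$ and $\CC_\ell$ be as in Proposition~\ref{p:abs}.

We first color $J\setminus\bigcup_\ell A'_\ell$ in at most $3\la$ partial coloring steps, as in part (b). Let $J'$ be the set still uncolored before a step. If a level $\ell\le\ell^*$ is critical for $J'$, we intersect $\KK_{J'}$ with the convex set from Proposition~\ref{p:abs}(ii). By (D) and Lemma~\ref{l:slabs} the intersection has measure at least $e^{-|J'|/32}$, so Lemma~\ref{l:partial} still applies.

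A step adds nothing to an overfull level, since its error there is an integer of absolute value at most $4/5$. It adds at most $8\tau$ to each cell of an underfull level. The resulting coloring $x$ therefore has the following errors.
\begin{itemize}
\item For $\ell\le\ell^*$, the vector $B_\ell x$ is within $\ell_\infty$-distance $O(\la\tau)$ of a point $\xi_\ell\in3\la\cdot4\la^{-2}\CC_\ell\subseteq\CC_\ell$.
\item Level $\ell^*+1$, if it exists, is critical in $O(\log\la)$ steps. So its error is $O(\sqrt w\log\la+\la\tau)$.
\item The higher levels are always underfull, because $|J|<2T_{\ell^*+1}\le\la^{-12}d_{\ell^*+2}$. Each has error $O(\la\tau)$.
\end{itemize}
Finally, we color each $A'_\ell$ by Proposition~\ref{p:abs}(i) with the target $-\xi_\ell$. This cancels $\xi_\ell$ and adds at most $2L\tau$ to the error of every level. The errors of all levels now sum to
\[
O(\sqrt w\log\la+L\la\tau)=O(\sqrt w\log\la).
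\]
Every set of $\FF$ is a disjoint union of pieces from distinct levels, so the same bound holds for its imbalance.
\end{proof}

\end{document}
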